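\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Ee}{\mathcal E}

\begin{document}

\title[The trace of the Green operator]{The Trace of the Green Operator on a K\"ahler Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We prove that, among K\"ahler metrics of given volume on $\CP$, the Fubini--Study metric is the unique minimizer, up to automorphisms, of the regularized trace of the inverse Laplacian. This extends to complex dimension two a theorem of Morpurgo on the two-sphere. The same holds for the trace of $(\Delta+m)^{-1}$ for every $m>0$, and for the spectral zeta function on $(0,1)$.

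These results come from a comparison theorem for Schr\"odinger operators on any polarized surface with semistable tangent bundle, in which no bound on the curvature is assumed. For the conformal Laplacian it gives a sharp lower bound, in terms of the volume, for the mean ADM mass of the conformal blow-ups of the surface.

\section{Definition and Properties of the Regularized Trace}

Let $X$ be a compact connected complex surface with an ample line bundle $L$. Let $g$ be a K\"ahler metric with K\"ahler form $\omega\in\pi c_1(L)$, scalar curvature $S$ and Laplacian $\Delta=d^*d$. Write $\av{f}$ for the mean value of a function on $(X,g)$, and set
\begin{equation}\label{e:data}
b=\sqrt{L^2},\qquad \kappa=\frac{c_1(X)\cdot L}{3L^2}.
\end{equation}
Then $\vol(X)=\pi^2b^2/2$ and $\av S=24\kappa$. For $(\CP,\mathcal O(1))$ one has $b=\kappa=1$, and the Fubini--Study metric has holomorphic sectional curvature $4$. Its pull-backs by automorphisms are also called Fubini--Study metrics.

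Let $W$ be a smooth real function such that $A=\Delta+W$ is strictly positive. Testing on the constants shows that
\[
m:=\av W>0 .
\]

\begin{defn}
The regularized trace $\Tr_\zeta A^{-1}$ is the constant term at $s=1$ of the meromorphic continuation of $\zeta(A,s)=\Tr A^{-s}$. For $\Delta$ itself the definition is the same, with the zero eigenvalue omitted.
\end{defn}

The Green function $G$ of $A$ has an expansion, uniform in $y$ as $v\to0$,
\begin{equation}\label{e:robin}
4\pi^2G(\exp_yv,y)=\frac{1+\frac1{12}\Ric(v,v)}{|v|^2}
+\frac14\Bigl(W-\frac S6\Bigr)(y)\log|v|^2+\rho_A(y)+o(1).
\end{equation}
This defines the \emph{Robin function} $\rho_A$. With $\gamma$ denoting Euler's constant, one has (see Sect.~2)
\begin{equation}\label{e:trace}
\Tr_\zeta A^{-1}=\frac{b^2}{8}\Bigl(\av{\rho_A}+\tfrac12(\log2-\gamma)(m-4\kappa)\Bigr).
\end{equation}
Unlike the heat coefficients, this number is not the integral of a local invariant.

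On $S^2=\mathbb{CP}^1$ the round metric maximizes the first eigenvalue at fixed area (Hersch \cite{He}) and minimizes $\Tr_\zeta\Delta^{-1}$ (Morpurgo \cite{Mo}, see also \cite{St}). Bourguignon, Li and Yau \cite{BLY} extended the first statement to K\"ahler metrics on $\mathbb{CP}^n$. The second has been pursued in higher dimensions within conformal classes, for conformally covariant operators \cite{Mo,Ok,Lu}. There the trace is an explicit functional of the conformal factor. No such formula is available in a K\"ahler class, and to our knowledge it has not been known whether the Fubini--Study metric of $\CP$ is a minimizer. We prove that it is, as a case of a general comparison.

The model is the complex space form of dimension two and holomorphic sectional curvature $4\kappa$. Let $r$ be the distance from a point, and put $x=\sin^2(\sqrt\kappa\,r)/\kappa$, with $x=r^2$ if $\kappa=0$. When $\kappa b\le1$, the ball $\{x\le b\}$ has the same volume as $X$. Its Neumann Green function for $\Delta+m$, with pole at the centre, is $F(x)/4\pi^2$, where
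\begin{equation}\label{e:ode}
4(pF')'=m\,xF,\qquad (pF')(b)=0,\qquad p(x)=x^2(1-\kappa x),
\end{equation}
and, as $x\to0$,
\begin{equation}\label{e:F}
F(x)=\frac1x+c\log x+B+O(x\log x),\qquad c=\frac m4-\kappa .
\end{equation}
The number $B=B(\kappa,b,m)$ is determined by these conditions. Since $1/x=r^{-2}+\kappa/3+o(1)$ and $\Ric=6\kappa g$ in the model, the Robin constant at the centre is $B-\kappa/6$.

\begin{thm}\label{t:main}
Suppose that $TX$ is slope semistable with respect to $L$. Then $\kappa b\le1$, and for every K\"ahler metric in $\pi c_1(L)$ and every positive operator $A=\Delta+W$,
\begin{equation}\label{e:main}
\av{\rho_A}\ \ge\ B(\kappa,b,m)-\frac\kappa6 .
\end{equation}
\end{thm}

The hypothesis concerns only $(X,L)$. It holds whenever $c_1(L)$ contains a K\"ahler--Einstein form \cite{Ko}. It therefore covers $\CP$, canonically polarized surfaces, and all polarized K3, Enriques and abelian surfaces.

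\begin{thm}\label{t:cp2}
For every K\"ahler metric on $\CP$ of volume $\pi^2/2$ and every positive operator $\Delta+W$,
\begin{equation}\label{e:cp2}
\Tr_\zeta(\Delta+W)^{-1}\ \ge\ \Tr_\zeta\bigl(\Delta_{\FS}+\av W\bigr)^{-1}.
\end{equation}
Equality holds if and only if the metric is Fubini--Study and $W$ is constant.
\end{thm}

\begin{thm}\label{t:zeta}
Let $g$ be a K\"ahler metric on $\CP$ of volume $\pi^2/2$ which is not Fubini--Study. Then
\begin{equation}\label{e:morpurgo}
\Tr_\zeta\Delta_g^{-1}>\Tr_\zeta\Delta_{\FS}^{-1}.
\end{equation}
Moreover, for $0<s<1$ and $m>0$,
\begin{equation}\label{e:zeta}
\zeta(\Delta_g,s)>\zeta(\Delta_{\FS},s),\qquad
\frac{\det_\zeta(\Delta_g+m)}{\det_\zeta\Delta_g}>
\frac{\det_\zeta(\Delta_{\FS}+m)}{\det_\zeta\Delta_{\FS}},
\end{equation}
where $\log\det_\zeta A=-\zeta'(A,0)$.
\end{thm}

\begin{rem}
{\rm [1]} At $s=0$ the zeta inequality becomes local. The heat coefficient formulas \cite{Gi} reduce it there to Calabi's observation \cite{Ca} that constant scalar curvature minimizes $\int S^2$ in a K\"ahler class.

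\smallskip
\noindent{\rm [2]} For constant $W$, \eqref{e:cp2} says that $\Tr e^{-t\Delta_g}-\Tr e^{-t\Delta_{\FS}}$ has a non-negative Laplace transform. On $S^2$ the corresponding difference is conjectured to be non-negative for each $t$ (see \cite{FWW}). We do not prove such a pointwise statement, on $S^2$ or on $\CP$.
\end{rem}

Suppose now that the conformal Laplacian $A=\Delta+S/6$ is positive. Its \emph{mass} $\mathfrak m(y)$ is the constant term of $4\pi^2G$ in conformal normal coordinates at $y$, the conformal factor being $1$ at $y$. It is a fixed positive multiple of the ADM mass of the asymptotically flat metric $G(\cdot,y)^2g$ \cite{LP}. For Einstein metrics it was studied by Viaclovsky \cite{Vi}, and bounded below in terms of the volume by Gursky and Malchiodi \cite{GM}. The following bound needs no curvature equation.

\begin{cor}\label{c:mass}
Let $TX$ be semistable with respect to $L$, and let $g$ be a K\"ahler metric in $\pi c_1(L)$ with positive conformal Laplacian. Then $\beta=\kappa b\in(0,1]$ and
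\begin{equation}\label{e:mass}
\av{\mathfrak m}\ \ge\ \kappa\left(\frac16+\frac{1-\beta}{\beta+(1-\beta)\log(1-\beta)}\right)
\ \ge\ \frac{\pi}{6\sqrt{2\vol(X)}} .
\end{equation}
On $\CP$, equality holds precisely for the Fubini--Study metrics.
\end{cor}

\noindent{\bf Example.} On $\CP$ the operator $\Delta_{\FS}+4$ has eigenvalues $4n^2$ with multiplicities $n^3$, $n\ge1$. Hence, for K\"ahler metrics of volume $\pi^2/2$ with positive conformal Laplacian,
\[
\Tr_\zeta(\Delta+S/6)^{-1}\ge-\tfrac1{48}.
\]
The K\"ahler condition cannot be dropped. By \eqref{e:massrho} below, the left side is $(4\pi^2)^{-1}\int(\mathfrak m-S/72)$. In a conformal class at fixed volume, $\int\mathfrak m$ is bounded while $\int S$ is unbounded above (cf.\ \cite{Lu}).

\section{Preliminaries}

We begin with \eqref{e:robin} and \eqref{e:trace}. For $t\le1$ and $z=\exp_yv$ near $y$, the heat kernel of $A$ is \cite{Gi}
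\[
K_t(z,y)=(4\pi t)^{-2}e^{-|v|^2/4t}(a_0+a_1t)+e_t(z,y),
\]
where $e_t$ is bounded, $a_0=1+\frac1{12}\Ric(v,v)+O(|v|^3)$ and $a_1(y,y)=(S/6-W)(y)$. Put
\[
C(y)=-\frac1{16\pi^2}+\int_0^1e_t(y,y)\,dt+\int_1^\infty K_t(y,y)\,dt .
\]
Integration over $t$ gives \eqref{e:robin}, with $\rho_A/4\pi^2=C+(\log4-\gamma)a_1/16\pi^2$. The constant term at $s=1$ of $\Gamma(s)^{-1}\int t^{s-1}K_t(y,y)\,dt$ is $C+\gamma a_1/16\pi^2$. Comparing the two gives \eqref{e:trace}.

For the conformal Laplacian,
\begin{equation}\label{e:massrho}
\mathfrak m=\rho_A+S/72 .
\end{equation}
To see this, let $\mathsf P=\frac12(\Ric-Sg/6)$ be the Schouten tensor and $\sigma=|v|^2(1-\mathsf P(v,v)/6)$. Under $g\mapsto e^{2u}g$, the function $\sigma$ is multiplied by $e^{u(z)+u(y)}(1+O(|v|^3))$, and $G$ is multiplied by $e^{-u(z)-u(y)}$. By \eqref{e:robin}, $4\pi^2G-1/\sigma\to\rho_A+S/72$. This limit is therefore conformally covariant of weight $-2$. In conformal normal coordinates $\Ric(y)=0$, so the limit is $\mathfrak m(y)$.

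Next consider \eqref{e:ode} with $\kappa b\le1$. Up to scale there is one solution which is analytic at $b$ and satisfies the boundary condition. (If $\kappa b=1$, then $b$ is a regular singular point with both exponents zero.) Taking $F(b)>0$, the identity
\begin{equation}\label{e:flux}
-p(x)F'(x)=\frac m4\int_x^b sF(s)\,ds
\end{equation}
shows that $F$ is positive and decreasing, and that $pF'$ does not tend to zero at $0$. The exponents at $0$ are $0$ and $-1$. So $F$ can be normalized to satisfy \eqref{e:F}, and then
\begin{equation}\label{e:flux0}
-pF'=1-\frac{mx}4+O(x^2\log x),\qquad \int_0^b xF\,dx=\frac4m .
\end{equation}

Choose a Hermitian metric on $L$, locally $e^{-\varphi}$, with $\omega=\frac i2\partial\bar\partial\varphi$. For large $k$ give $V=H^0(X,L^k)$ its $L^2$ inner product. Its dimension is $b^2k^2/2+O(k)$. Let $P_0(y)\in\operatorname{End}V$ be the orthogonal projection whose kernel is the space of sections vanishing at $y$. Then
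\[
N_k(z,y)=\tr\bigl(P_0(z)P_0(y)\bigr)
\]
is the squared modulus of the normalized Bergman kernel.

We use the following consequence of the Bergman kernel expansion \cite{BBS,MM}. If $\operatorname{dist}(z,y)\ge k^{-1/2}\log k$, then $N_k=O(k^{-\infty})$. Otherwise, with $z=\exp_yv$,
\begin{equation}\label{e:bergman}
N_k(z,y)=e^{-k|v|^2}\Bigl(1-\frac{k}{24}H(v)\Bigr)+O(k^{-4/3}),
\end{equation}
where $H(v)$ is $|v|^4$ times the holomorphic sectional curvature of $v$. Both estimates are uniform. Indeed, the expansion gives $N_k=e^{-k\mathcal D}+O(k^{-4/3})$, where $\mathcal D$ is Calabi's diastasis. In K\"ahler normal coordinates $w$ at $y$,
\[
\mathcal D=|w|^2-\tfrac18H+O(|w|^5),\qquad |v|^2=|w|^2-\tfrac16H+O(|w|^5),
\]
so that $\mathcal D=|v|^2+H/24+O(|v|^5)$.

Let $A$ act on $\operatorname{End}V$-valued functions entry by entry.

\begin{lem}\label{l:I}
The number $\Ii_k=\av{\tr(P_0A^{-1}P_0)}$ satisfies
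\[
4k^2\Ii_k=k+c(1-\gamma-\log k)+\av{\rho_A}-\frac{5\kappa}6+o(1).
\]
\end{lem}

\begin{proof}
$\Ii_k$ is the mean over $y$ of $\int_XG(z,y)N_k(z,y)\,d\vol(z)$. In geodesic coordinates the volume density is $1-\Ric(v,v)/6+O(|v|^3)$. On the sphere $|v|^2=s$, the averages of $\Ric(v,v)$ and $H(v)$ are $Ss/4$ and $Ss^2/6$. The radial Euclidean measure is $\pi^2s\,ds$. By \eqref{e:robin} and \eqref{e:bergman}, four times the integral is therefore
\[
\int_0^\infty\Bigl(1-\frac{Ss}{48}-\frac{kSs^2}{144}
+\frac14\Bigl(W-\frac S6\Bigr)s\log s+\rho_As\Bigr)e^{-ks}\,ds+o(k^{-2}),
\]
uniformly in $y$. Now use $\int_0^\infty s\log s\,e^{-ks}ds=(1-\gamma-\log k)/k^2$ and take the mean.
\end{proof}

For a Hermitian $\operatorname{End}V$-valued function $Y$ in the Sobolev space $H^1$, put
\[
\Ee(Y)=\av{|dY|^2+W\tr Y^2},\qquad \Jj(Y)=2\av{\tr P_0Y}-\Ee(Y),
\]
using the Hilbert--Schmidt norm. Since $A>0$, completing the square gives
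\begin{equation}\label{e:var}
\Ii_k\ge\Jj(Y).
\end{equation}

Finally, we need two algebraic facts. In characteristic zero, duals and symmetric powers of slope semistable bundles are slope semistable \cite[Ch.~3]{HL}. Also, a product of $j$ very ample line bundles generates $j$-jets. Hence there is $\delta_0\in(0,b)$ such that, for all large $k$, $L^k$ generates the jets of order at most $\delta_0k$ at every point.

\section{Proofs}

We apply \eqref{e:var} to a function built from the whole filtration of $V$ by order of vanishing at a moving point. Projections onto holomorphic subbundles were used as test functions for the first eigenvalue in \cite{BLY,AGL}. On curves, the first two steps of the osculating flag were combined in \cite{Ro,KV}. Differentiating a section with respect to the moving point is an idea from \cite{EKL}, and bounding sheaves of jets by slopes of the tangent bundle goes back to \cite{RC}.

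Let $V_j(y)\subset V$ be the space of sections vanishing to order at least $j$ at $y$. Over a Zariski open set $U$ these spaces form holomorphic subbundles of $U\times V$. Let $\Pi_j(y)$ be the orthogonal projection onto $V_j(y)^\perp$, and put
\[
P_j=\Pi_{j+1}-\Pi_j,\qquad r_j=\operatorname{rank}P_j,\qquad
R_j=\operatorname{rank}\Pi_j=\sum_{i<j}r_i .
\]
This agrees with the earlier definition of $P_0$. Taking leading terms identifies $V_j/V_{j+1}$ with a space $T_j(y)$ of binary forms of degree $j$. So $r_j\le j+1$, with equality for $j\le\delta_0k$. Let $\nu$ be the last index with $r_\nu>0$.

\begin{lem}\label{l:flag}
On $U$, for $j\ge1$,
\begin{equation}\label{e:flag}
\partial\Pi_j=P_{j-1}(\partial\Pi_j)P_j,\qquad r_{j-1}\ge\min(r_j,j).
\end{equation}
In particular, the $d\Pi_j$ are pointwise orthogonal, and $\tr(P_i\,d\Pi_j)=0$ for all $i,j$.
\end{lem}

\begin{proof}
Let $y\mapsto s_y$ be a local holomorphic section of $V_j$. In a chart,
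\[
s_y(w)=\sum_{|\alpha|\ge j}c_\alpha(y)(w-y)^\alpha .
\]
Hence $\partial s_y/\partial y_a\in V_{j-1}(y)$. Its term of degree $j-1$ is $-\partial/\partial w_a$ of the term of degree $j$ in $s_y$.

Differentiating $\Pi_js=0$ gives $(\bar\partial\Pi_j)s=0$ and $(\partial\Pi_j)s=-\Pi_j\partial s$. The derivative of a projection is off-diagonal, so the adjoint of the first identity gives $\partial\Pi_j=\Pi_j(\partial\Pi_j)(1-\Pi_j)$. The second identity shows that $\partial\Pi_j$ kills $V_{j+1}$ and has range in $V_{j-1}\cap V_j^\perp$. This proves the first formula.

We have also seen that directional derivatives map $T_j(y)$ into $T_{j-1}(y)$. If $r_j=j+1$, this gives $r_{j-1}=j$. Otherwise there is a linear form $\lambda$ with $\lambda^j\notin T_j(y)$, since $j$-th powers span the forms of degree $j$. The derivative along $\ker\lambda$ is then injective on $T_j(y)$, and $r_{j-1}\ge r_j$.
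\end{proof}

From now on $TX$ is semistable.

\begin{lem}\label{l:energy}
The function $\Pi_j$ belongs to $H^1(X)$, and
\begin{equation}\label{e:D}
D_j:=\tfrac18\av{|d\Pi_j|^2}\ \le\ \sum_{i<j}r_i\Bigl(k-\frac{3\kappa i}2\Bigr).
\end{equation}
For $j\le\delta_0k$ the right side equals $\frac12j(j+1)\bigl(k-\kappa(j-1)\bigr)$.
\end{lem}

\begin{proof}
Let $\mathcal Q_j$ be the image of $V\otimes\mathcal O_X$ in the jet bundle $J^{j-1}(L^k)$. It is torsion free, hence locally free outside a finite set. It defines a rational map $\Phi$ from $X$ to a Grassmannian, holomorphic outside that set, which extends $y\mapsto V_j(y)$.

The metric $\frac12\tr(d\Pi^2)$ on the Grassmannian has a K\"ahler form $\omega_{\rm Gr}$ representing $\pi$ times the first Chern class of the tautological quotient. Since $\Phi$ is holomorphic,
\begin{equation}\label{e:CW}
|d\Pi_j|^2\,d\vol=4\,\Phi^*\omega_{\rm Gr}\wedge\omega .
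\end{equation}
Resolve $\Phi$ by blowing up points. The exceptional curves have degree zero against the pull-back of $L$, so the integral of \eqref{e:CW} is $4\pi^2c_1(\mathcal Q_j)\cdot L$. Thus $D_j=c_1(\mathcal Q_j)\cdot L/b^2$. Since $\Pi_j$ is bounded and points have capacity zero, $\Pi_j\in H^1(X)$.

The kernel of $\mathcal Q_{i+1}\to\mathcal Q_i$ is a subsheaf of rank $r_i$ in $\operatorname{Sym}^i\Omega_X^1\otimes L^k$. That bundle is semistable of slope $b^2(k-3\kappa i/2)$. Adding the degrees gives \eqref{e:D}.
\end{proof}

The ranks $r_j$ may be smaller than in the model. We therefore measure position in the flag by dimension. Define $t_j\ge0$, $\tau_j$ and $x_j$ by
\[
R_j=\tfrac12t_j(t_j+1),\qquad \tau_j=t_{j+1}-t_j,\qquad x_j=\min(t_j/k,\,b).
\]
Then $t_j=j$ for $j\le\delta_0k$, and $t_{\nu+1}=bk+O(1)$.

\begin{lem}\label{l:cond}
One has $\kappa b\le1$. Moreover, uniformly for $1\le j\le\nu$,
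\begin{equation}\label{e:cond}
\tau_j\le1,\qquad D_j\tau_j\le\tfrac12k^3p(x_j)+O(k^2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:flag}, $r_{i-1}\ge r_i-1$ for all $i\ge1$. Hence $R_j\ge r_j(r_j-1)/2$, that is, $r_j\le t_j+1$. This is equivalent to $\tau_j\le1$.

Suppose $\kappa\ge0$. Since $r_i\le i+1$ and $\sum_{i<j}r_i=R_j$,
\[
\sum_{i<j}ir_i\ge\sum_{i<\lfloor t_j\rfloor}i(i+1)=\tfrac13t_j^3+O(k^2).
\]
So \eqref{e:D} gives $0\le D_j\le\frac12k^3p(x_j)+O(k^2)$, which implies \eqref{e:cond}. The same estimate holds for $j=\nu+1$. Letting $k\to\infty$ in that case gives $p(b)\ge0$, that is, $\kappa b\le1$.

Suppose $\kappa<0$. By \eqref{e:flag}, the sequence $r_i/(i+1)$ is non-increasing. Chebyshev's sum inequality with weights $i+1$, and comparison of the $j$-th term with the weighted mean of the earlier terms, give
\[
\sum_{i<j}ir_i\le\tfrac23(j-1)R_j,\qquad r_j\le 2R_j/j .
\]
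Since $r_j\ge\tau_jt_j$, the second inequality gives $j\tau_j\le t_j+1$. Therefore
\[
D_j\tau_j\le R_j\bigl(k+|\kappa|j\bigr)\tau_j\le R_j\bigl(k+|\kappa|(t_j+1)\bigr),
\]
which is \eqref{e:cond}.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{t:main}}

\begin{proof}
Fix a small $\delta\in(0,\delta_0)$. Put $\ell=\lfloor\delta k\rfloor$ and $E=F(\ell/k)-k/\ell$. Define
\[
f_j=\begin{cases}k/(j+1)+E,&0\le j\le\ell-1,\\ F(x_{j+1}),&\ell-1\le j\le\nu,\end{cases}
\qquad Y=\frac1{4k^2}\sum_{j=0}^\nu f_jP_j .
\]
The two formulas agree at $j=\ell-1$. We have $4k^2dY=\sum_{j\ge1}(f_{j-1}-f_j)\,d\Pi_j$. The functions $\tr P_0Y$ and $\tr Y^2$ are constant on $U$. Hence, by Lemmas \ref{l:flag} and \ref{l:energy},
\begin{equation}\label{e:J}
4k^2\Jj(Y)=2f_0-\frac2{k^2}\sum_{j=1}^\nu D_j(f_{j-1}-f_j)^2-\frac m{4k^2}\sum_{j=0}^\nu r_jf_j^2 .
\end{equation}
Below, $o(1)$ refers to $k\to\infty$ with $\delta$ fixed. Let $h_\ell=\sum_{j=1}^\ell1/j$.

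For $1\le j<\ell$ one has $f_{j-1}-f_j=k/(j(j+1))$. Lemma \ref{l:energy} gives
\begin{align*}
\frac2{k^2}\sum_{j=1}^{\ell-1}D_j(f_{j-1}-f_j)^2
&\le\sum_{j=1}^{\ell-1}\frac{k-\kappa(j-1)}{j(j+1)}\\
&=k-\frac1\delta-\kappa(h_\ell-2)+o(1).
\end{align*}
Since $r_j=j+1$ in this range and $E=O(\log\delta)$,
\[
\frac m{4k^2}\sum_{j=0}^{\ell-1}r_jf_j^2=\frac m4h_\ell+O(\delta\log\delta).
\]

For $j\ge\ell$, the Cauchy--Schwarz inequality gives
\[
(f_{j-1}-f_j)^2\le\frac{\tau_j}k\int_{x_j}^{x_{j+1}}F'(x)^2\,dx .
\]
The points $x_j$ have spacing at most $1/k$, and $F$ is smooth on $[\delta,b]$. Also $r_j=\tau_j(t_j+O(1))$. By Lemma \ref{l:cond}, the terms with $j\ge\ell$ which are subtracted in \eqref{e:J} total at most
\begin{align*}
\int_\delta^b\Bigl(pF'^2+\frac m4xF^2\Bigr)dx+o(1)
&=-p(\delta)F'(\delta)F(\delta)+o(1)\\
&=\frac1\delta+E-\frac m4+O(\delta\log\delta)+o(1).
\end{align*}
Here we used \eqref{e:ode} and \eqref{e:flux0}.

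As $2f_0=2k+2E$, these estimates give
\[
4k^2\Jj(Y)\ge k+E-c\,h_\ell+c-\kappa+O(\delta\log\delta)+o(1).
\]
Now $h_\ell=\log k+\log\delta+\gamma+o(1)$ and $E=c\log\delta+B+O(\delta\log\delta)+o(1)$. Thus
\[
4k^2\Jj(Y)\ge k+c(1-\gamma-\log k)+B-\kappa+O(\delta\log\delta)+o(1).
\]
The divergent terms are exactly those of Lemma \ref{l:I}. Write
\[
\Theta=\av{\rho_A}-B+\kappa/6 .
\]
By \eqref{e:var},
\begin{equation}\label{e:gap}
0\le\limsup_{k\to\infty}4k^2\bigl(\Ii_k-\Jj(Y)\bigr)\le\Theta+O(\delta\log\delta).
\end{equation}
Letting $\delta\to0$ gives $\Theta\ge0$.
\end{proof}

The case of equality requires information on the function $|d\Pi_j|^2$ itself. For $j\le\delta_0k$ one has $\mathcal Q_j=J^{j-1}(L^k)$, and
\[
\det\mathcal Q_j\cong L^{kR_j}\otimes K_X^{n_j},\qquad n_j=(j-1)j(j+1)/6 .
\]
Write the metric on this line bundle induced by the quotient map from $V$ as $e^{-\psi_j}$ times the metric induced by those of $L$ and $X$. Taking curvatures in \eqref{e:CW} gives
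\begin{equation}\label{e:local}
|d\Pi_j|^2=8kR_j-n_jS-\Delta\psi_j .
\end{equation}

\begin{lem}\label{l:osc}
There is a constant $C$ such that, for all small $\varepsilon>0$, all $k\ge k_0(\varepsilon)$ and all $1\le j\le2\varepsilon k$, the oscillation of $\psi_j$ on $X$ is at most $C\varepsilon^4k^3$.
\end{lem}

\begin{proof}
At $y\in X$ choose coordinates $w$ and a frame of $L$ with $\varphi=|w|^2+O(|w|^4)$, uniformly in $y$. Identify $\mathcal Q_j(y)$ with the polynomials $q$ of degree less than $j$. Let $\|q\|_y$ be the quotient norm, and put
\[
\|q\|_0^2=\int_{\mathbb C^2}|q|^2e^{-k|w|^2}.
\]
Up to a constant independent of $y$, $-\psi_j(y)$ is the logarithm of the determinant of $\|\cdot\|_y^2$ relative to $\|\cdot\|_0^2$. Since $R_j=O(\varepsilon^2k^2)$, it is enough to prove
\begin{equation}\label{e:norms}
e^{-C\varepsilon^2k}\|q\|_0^2\le\|q\|_y^2\le e^{C\varepsilon^2k}\|q\|_0^2 .
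\end{equation}

Let $\mathcal B=\{|w|^2<M\varepsilon\}$, where $M\ge6$ will be fixed independently of $\varepsilon$. Assume $\varepsilon^2k\ge1$. On $\mathcal B$, the measure $e^{-k\varphi}d\vol$ agrees with the Gaussian measure up to a factor $e^{\pm C\varepsilon^2k}$.

Monomials are orthogonal on $\mathcal B$ for the Gaussian measure. If $|\alpha|<j$, the mean of $|w|^2$ for the density $|w^\alpha|^2e^{-k|w|^2}$ is $(|\alpha|+2)/k\le3\varepsilon$. So at least half of the mass of that density lies in $\mathcal B$. Any holomorphic function with jet $q$ therefore has squared Gaussian norm at least $\frac12\|q\|_0^2$ on $\mathcal B$. This proves the lower bound in \eqref{e:norms}.

For the upper bound, rescale two fixed cut-off functions with values in $[0,1]$ to obtain $\chi,\chi_1\in C_c^\infty(\mathcal B)$. Choose them so that $\chi_1=1$ near $0$ and $\chi=1$ near $\operatorname{supp}\chi_1$. The weight
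\[
\theta=(j+1)\chi_1\log\bigl(|w|^2/(M\varepsilon)\bigr)\le0
\]
satisfies $i\partial\bar\partial\theta\ge-C_0kM^{-1}\omega$, with $C_0$ independent of $M$. Fix $M$ so large that, for large $k$, the curvature of $L^k\otimes K_X^{-1}$ with weight $e^{-\theta}$ is at least $k\omega$. The H\"ormander estimate \cite{De} gives a section $\xi$ of $L^k$ with $\bar\partial\xi=q\,\bar\partial\chi$ and
\[
\int_X|\xi|^2e^{-\theta}\,d\vol\le\frac C{k\varepsilon}\int_{\mathcal B}|q|^2e^{-k\varphi}\,d\vol .
\]
Here we used that $\theta=0$ on the support of $\bar\partial\chi$. Near $y$ the section $\xi$ is holomorphic, and finiteness of the left side forces it to vanish to order $j$. Hence $\chi q-\xi$ is an element of $V$ with jet $q$. Since $e^{-\theta}\ge1$, it satisfies the upper bound in \eqref{e:norms}.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{t:cp2}}

\begin{proof}
Here $L=\mathcal O(1)$ and $\kappa=b=1$. The model ball is all of $\CP$, and $F/4\pi^2$ is the Green function of $\Delta_{\FS}+m$. By \eqref{e:trace}, the two sides of \eqref{e:cp2} differ by $\Theta/8\ge0$. It remains to determine when $\Theta=0$.

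Keep the function $Y$ of the preceding proof. For Hermitian $Z\in H^1$ put
\[
\Lambda(Z)=\av{\tr\bigl(P_0Z-dY\cdot dZ-WYZ\bigr)} .
\]
Applying \eqref{e:var} to $Y+sZ$ and optimizing in $s\in\mathbb R$ gives
\begin{equation}\label{e:CS}
\Lambda(Z)^2\le\bigl(\Ii_k-\Jj(Y)\bigr)\,\Ee(Z).
\end{equation}

First take $Z=(W-m)I$. Then $\Ee(Z)=O(k^2)$ and $\Lambda(Z)=-\av{(W-m)^2}\tr Y$. By \eqref{e:flux0}, $\tr Y=1/m+O(\delta)+o(1)$. If $\Theta=0$, then \eqref{e:gap} and \eqref{e:CS}, with $k\to\infty$ followed by $\delta\to0$, give $W\equiv m$.

Now let $W\equiv m$, and suppose that $u=S-24$ is not identically zero. We prove the following uniform statement:
\begin{equation}\label{e:uniform}
\inf_{0<m\le m_0}\Theta>0\qquad\text{for every }m_0\ge1 .
\end{equation}

Since $F$ is decreasing, \eqref{e:flux} and \eqref{e:flux0} give $-pF'\le1-x^2$ and $F(1)\le8/m$. Hence $F\le8/m+2/x$. Inserting this in $-pF'=1-\frac m4\int_0^xsF\,ds$ gives $-pF'\ge1-x^2-mx/2$. In particular,
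\begin{equation}\label{e:slope}
-F'(x)\ge\tfrac12\qquad\text{for }0<x\le1/(2m_0),\ \ 0<m\le m_0 .
\end{equation}

For $\varepsilon k\le j\le2\varepsilon k$ and large $k$, \eqref{e:local} and Lemma \ref{l:osc} give
\[
-\av{u\,|d\Pi_j|^2}=n_j\av{u^2}+\av{\psi_j\Delta u}
\ge\Bigl(\tfrac17\varepsilon^3\av{u^2}-C\varepsilon^4\av{|\Delta u|}\Bigr)k^3 .
\]
Fix $\varepsilon\le1/(6m_0)$ so small that the bracket is positive, and let $\delta<\varepsilon$. Take
\[
Z=\frac u{k^3}\sum_{\varepsilon k\le j\le2\varepsilon k}\Pi_j .
\]
The functions $\tr P_0Z$ and $\tr YZ$ are constant multiples of $u$, so they have mean zero. By Lemma \ref{l:flag} and \eqref{e:slope},
\[
\Lambda(Z)=-\frac1{4k^5}\sum_{\varepsilon k\le j\le2\varepsilon k}(f_{j-1}-f_j)\av{u\,|d\Pi_j|^2}\ge c_1k^{-2}.
\]
Since $D_j=O(k^3)$ and $\dim V=O(k^2)$, we also have $\Ee(Z)\le c_2k^{-2}$. The positive constants $c_1,c_2$ are independent of $k$, $\delta$ and $m\le m_0$. For each fixed $m$, let $k\to\infty$ and then $\delta\to0$ in \eqref{e:gap} and \eqref{e:CS}. This gives $\Theta\ge4c_1^2/c_2$, which proves \eqref{e:uniform}.

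Thus $\Theta=0$ forces both $W$ and $S$ to be constant. The Ricci form is then harmonic and cohomologous to $6\omega$, so $g$ is K\"ahler--Einstein. Such a metric is unique up to automorphisms \cite{BM}, so $g$ is Fubini--Study. The converse is clear.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{t:zeta}}

\begin{proof}
Let $\mathcal Z(t)=\Tr e^{-t\Delta_g}-\Tr e^{-t\Delta_{\FS}}$. The volumes and the total scalar curvatures agree, so $\mathcal Z$ is bounded near $0$. The zero modes cancel, so it decays exponentially at infinity. Hence, for all $m\ge0$,
\[
T(m):=\Tr_\zeta(\Delta_g+m)^{-1}-\Tr_\zeta(\Delta_{\FS}+m)^{-1}
=\int_0^\infty e^{-mt}\mathcal Z(t)\,dt ,
\]
and $T$ is continuous on $[0,\infty)$. The scalar curvature of $g$ is not constant. So \eqref{e:uniform} gives $T(m)>0$ for all $m\ge0$, including $m=0$. This proves \eqref{e:morpurgo}.

For $0<s<1$, insert $t^{s-1}=\Gamma(1-s)^{-1}\int_0^\infty m^{-s}e^{-mt}dm$ in the Mellin transform of $\mathcal Z$. Fubini's theorem gives
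\[
\zeta(\Delta_g,s)-\zeta(\Delta_{\FS},s)=\frac{\sin\pi s}\pi\int_0^\infty m^{-s}T(m)\,dm>0 .
\]
Finally, the logarithms of the two determinant ratios in \eqref{e:zeta} differ by
\[
\int_0^\infty\frac{1-e^{-mt}}t\,\mathcal Z(t)\,dt=\int_0^mT(\mu)\,d\mu>0 .\qedhere
\]
\end{proof}

\medskip
\noindent{\bf Proof of Corollary \ref{c:mass}}

\begin{proof}
Here $m=4\kappa$, so $\kappa>0$ and $c=0$. Both $1/x$ and $-\log(1-\kappa x)/(\kappa x)$ solve the differential equation in \eqref{e:ode}. The boundary condition gives
\[
F(x)=\frac1x-B\,\frac{\log(1-\kappa x)}{\kappa x},\qquad
B=\frac{\kappa(1-\beta)}{\beta+(1-\beta)\log(1-\beta)},
\]
with $B=0$ if $\beta=1$. By \eqref{e:massrho} and Theorem \ref{t:main}, $\av{\mathfrak m}\ge B+\kappa/6$. This is the first inequality.

The denominator of $B$ lies in $(0,\beta]$. Therefore
\[
B+\frac\kappa6\ge\frac{1-\beta}b+\frac\beta{6b}\ge\frac1{6b}=\frac\pi{6\sqrt{2\vol(X)}} .
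\]
On $\CP$ one has $\beta=1$. After rescaling to $L=\mathcal O(1)$, the case of equality follows from Theorem \ref{t:cp2}.
\end{proof}

\end{document}
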